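\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\Large\bf Condensation and energy cascades for the\\ Gross--Pitaevskii equation in a generic trap}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Confined nonlinear waves are expected to condense: the particles gather in a coherent state while the excess energy moves to ever higher modes. This work proves it for the defocusing cubic Gross--Pitaevskii equation in two and three dimensions, with a Baire-generic smooth confining potential that can be prescribed freely on any ball. We show that every invariant probability measure on the energy space is carried by standing waves. Consequently, \emph{every} solution approaches the set of standing waves outside a set of times of density zero. In the same sense, every solution with energy below that of the first excited standing wave condenses completely on the ground state. At each particle number, outside a discrete set of energies, every solution sends a fixed amount of energy to arbitrarily high modes. No smallness, symmetry or randomness of the initial data is assumed.
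\end{abstract}

\section{Introduction}

A nonlinear wave in a trap has no friction and cannot radiate to infinity. Numerical experiments and statistical arguments nevertheless indicate that it relaxes, with the high modes acting as a reservoir that absorbs energy but almost no particles \cite{ZPSY,Pomeau,JJ,CJPPR}. Deriving this behavior from the reversible equation of motion is an old problem. Biasi and G\'erard \cite{BG} exhibited it through explicit solutions of specially designed Hamiltonian systems. They asked how common it is, and whether it occurs in established models such as those associated with the nonlinear Schr\"odinger equation. We show that in a generic trap the nonlinear Schr\"odinger equation itself relaxes, from all initial data.

\subsection{Trapped nonlinear waves}

We study
\begin{equation}\label{GP}
i\partial_tu=-\Delta u+V(x)u+|u|^2u,\qquad x\in\R^d,\quad d\in\{2,3\},
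\end{equation}
where $V$ is a \emph{trap}: a smooth function with $V\ge0$ and $V(x)\to\infty$ as $|x|\to\infty$. The particle number and the energy,
\[
N(u)=\int|u|^2,\qquad E(u)=\int|\nabla u|^2+V|u|^2+\tfrac12|u|^4,
\]
are defined on the Hilbert space $\Sigma_V$ with squared norm $Q_V(u)=\int|\nabla u|^2+(1+V)|u|^2$. This space embeds compactly in $L^2$. Thus $-\Delta+V$ has an orthonormal basis of modes $e_n$, with frequencies $\omega_0<\omega_1\le\omega_2\le\dots\to\infty$, and we write $u(t)=\sum_n\alpha_n(t)e_n$.

A \emph{standing wave} is a solution $e^{-i\omega t}\phi(x)$. We denote by $\cS\subset\Sigma_V$ the set of their profiles $\phi$, including $0$, and put
\[
\cS_{N,E}=\{\phi\in\cS:\ N(\phi)=N,\ E(\phi)\le E\}.
\]
For $N>0$, the energies of the profiles with particle number $N$ form a locally finite set of \emph{levels} $E_0(N)<E_1(N)<\cdots$ (Lemma~\ref{levels}). The lowest is attained only by the positive ground state $\phi_N$ and its phase rotations.

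\subsection{Energy cascades}

The transfer of energy to high modes is usually measured by the norms
\[
\|u\|_\xi=\Big(\sum_n(1+\omega_n)^{2\xi}|\alpha_n|^2\Big)^{1/2},
\]
which the conservation laws control only for $\xi\le1/2$. For the cubic Schr\"odinger equation, large finite growth on $\mathbb T^2$ was obtained in \cite{CKSTT}, and unbounded orbits on $\R\times\mathbb T^2$ in \cite{HPTV}. Chen \cite{Chen} recently constructed, for each $s>1$, a solution on $\mathbb T^2$ whose $H^s$ norm tends to infinity. In the harmonic trap, growth has been produced with a time-dependent perturbation of the potential \cite{Chabert}. For the integrable cubic Szeg\H{o} equation, generic smooth orbits are unbounded \cite{GG}. Finite-time cascades in fully resonant systems appear in \cite{BG,BCEI}. These results concern special or Baire-generic solutions. The cascades below occur for every solution on an energy surface.

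\subsection{Condensation}

In \cite{BG}, condensation means $|\alpha_n|^2\to N\delta_{0,n}$. Its counterpart for \eqref{GP} is
\[
\inf_{\vartheta\in\R}\|u(t)-e^{i\vartheta}\phi_N\|_{L^2}\longrightarrow0\qquad\text{although}\qquad E(u)>E_0(N).
\]
Rigorous results of this kind exist for the kinetic equation of wave turbulence \cite{EV}. Chatterjee \cite{Chatterjee} proved a statistical version: microcanonical measures of the discretized focusing equation concentrate on the ground state in the continuum and infinite-volume limit. He formulated the dynamical statement through time averages, as we do.

Deterministic relaxation is known in systems with continuous spectrum, for example for small solutions in a potential well \cite{SW}, and for a Klein--Gordon field coupled to a nonlinear oscillator \cite{KK}. The method of \cite{KK} is the closest to ours. One shows that a solution which does not radiate has compact time spectrum, and the Titchmarsh convolution theorem then leaves a single frequency; see also \cite{Comech}. For Schr\"odinger equations, the absence of radiation only confines the spectrum to a half-line, and that theorem does not apply \cite[Remark~3.12]{Komech}. In a trap there is, in addition, no continuous spectrum at all.

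\section{Main results}

The set $\cV$ of all traps is a complete metric space for
\[
\dist(V,V')=\sup_{\R^d}\Big|\frac1{1+V}-\frac1{1+V'}\Big|+\sum_{k\ge1}2^{-k}\min\big(1,\|V-V'\|_{C^k(\{|x|\le k\})}\big).
\]
Two traps are close if they are close on a large ball and both high outside it. For a trap $V_*$ and a ball $B$, let $\cV(V_*,B)$ be the closed subspace of traps equal to $V_*$ on $B$.

\subsection{Results on relaxation}

\begin{theorem}\label{main}
There is a $G_\delta$ set $\cG\subset\cV$, dense in $\cV$ and meeting every $\cV(V_*,B)$ in a dense subset, such that the following holds for $V\in\cG$.
\begin{enumerate}
\item[(i)] Each $u_0\in\Sigma_V$ is the initial value of a unique solution $u\in L^\infty(\R;\Sigma_V)$ of \eqref{GP}. It is continuous in $\Sigma_V$ and conserves $N$ and $E$.
\item[(ii)] Every Borel probability measure on $\Sigma_V$ that is invariant under the flow is carried by $\cS$.
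\item[(iii)] For all $N>0$ and $E\ge E_0(N)$,
\begin{equation}\label{avg}
\lim_{T\to\infty}\ \sup_{N(u_0)=N,\ E(u_0)\le E}\ \frac1T\int_0^T\dist_{L^2}\big(u(t),\cS_{N,E}\big)\,dt=0 .
\end{equation}
\end{enumerate}
\end{theorem}

A nonnegative almost periodic function with zero mean vanishes. Hence, in these traps, the standing waves are the only periodic, quasi-periodic or almost periodic solutions of finite energy.

\subsection{Results on condensation and dual cascades}

We write $\lim^*$ and $\liminf^*$ for limits as $t\to\infty$ within a set of times of density one, which may depend on the solution.

\begin{theorem}\label{cond}
Let $V\in\cG$. Every solution with particle number $N>0$ and energy $E<E_1(N)$ condenses completely:
\[
{\lim}^*\ \inf_{\vartheta\in\R}\|u(t)-e^{i\vartheta}\phi_N\|_{L^2}=0 .
\]
Moreover, $E_1(N)\ge\omega_1N-C_VN^2$. In particular, if $a_0\neq0$, the two-mode datum $\eps(a_0e_0+a_1e_1)$ condenses for all small $\eps>0$.
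\end{theorem}

The initial condensate fraction can therefore be arbitrarily small. The next result describes the opposite motion of the energy, and holds at arbitrarily high energies.

\begin{theorem}\label{casc}
Let $V\in\cG$ and $N>0$. Suppose that $E>E_0(N)$ is not a level, and let $E_-$ be the largest level below it. Every solution with particle number $N$ and energy $E$ satisfies
\begin{equation}\label{tail}
{\liminf}^*\ \sum_{n\ge n_0}\omega_n|\alpha_n(t)|^2\ \ge\ E-E_->0\qquad\text{for every }n_0,
\end{equation}
along a set of times independent of $n_0$. Consequently $\lim^*\|u(t)\|_\xi=\infty$ for every $\xi>1/2$, where the norm is allowed to take the value $+\infty$.
\end{theorem}

Some condition on the trap is necessary. For $V=|x|^2$, a slightly displaced ground state oscillates rigidly forever. Theorem~\ref{main} says that all such motions can be destroyed by changing the potential outside an arbitrarily large ball.

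\section{Generic traps: well-posedness \& general strategy}\label{sec3}

\subsection{Weak solutions}

Let $\Omega$ be the open unit ball and $S$ its boundary. A measurable potential $V\ge0$ is \emph{admissible} in either of two cases. In the first, it is locally bounded, and its \emph{domain} is $\R^d$. In the second, it is $+\infty$ outside $\Omega$ and at most $C(1-|x|)^{-2}$ inside, and its domain is $\Omega$. In the second case $\Sigma_V=H^1_0(\Omega)$ by Hardy's inequality. In both, test functions on the domain are dense in $\Sigma_V$. A potential given only on $\Omega$ is always extended by $+\infty$.

Fix $M>0$. Let $X(V)=X_M(V)$ be the set of $u\in C(\R;L^2_{\rm loc}(\R^d))$ which solve \eqref{GP} in distributions on the domain of $V$ and satisfy $Q_V(u(t))\le M$ for all $t$. The equation bounds $\partial_tu$ in the dual of $\Sigma_V$. Hence $N$ is conserved, and
\[
\|u(t)\|_{H^1}^2\le M,\qquad\|u(t)-u(s)\|_{L^2}^2\le C(M)|t-s| .
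\]
These two inequalities define a compact metrizable subset $\mathcal K$ of $C(\R;L^2_{\rm loc})$, independent of $V$. A probability measure on $\mathcal K$ is \emph{stationary} if it is invariant under time translations. We write $V_k\rightsquigarrow V$ if $V_k\to V$ almost everywhere and the $V_k$ are uniformly bounded on compact subsets of the domain of $V$.

\begin{lemma}\label{compact}
Let $V_k\rightsquigarrow V$ be admissible. Every limit of solutions $u_k\in X(V_k)$ belongs to $X(V)$. Every weak limit of stationary measures on $X(V_k)$ is a stationary measure on $X(V)$.
\end{lemma}

\begin{proof}
The bound on $Q_V$ follows from Fatou's lemma and weak lower semicontinuity. Convergence in $\mathcal K$ implies convergence in $C(\R;L^3_{\rm loc})$, so the equation passes to the limit. Each point in the support of a weak limit of measures is a limit of points in their supports.
\end{proof}

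\subsection{Well-posedness}

Below, \emph{generic} means on a $G_\delta$ set with the density properties of Theorem~\ref{main}. By Baire's theorem, countably many generic properties hold simultaneously for a generic trap.

\begin{proposition}\label{wp}
Theorem~\ref{main}(i) holds for a generic trap, and the flow is then continuous for the $L^2$ topology on each set $\{N+E\le M\}$.
\end{proposition}

\begin{proof}
For any trap, Galerkin approximation gives a solution on $\R$ with $N(u(t))=N(u_0)$ and $E(u(t))\le E(u_0)$.

Fix $M,\eta>0$. Consider the traps for which two elements of $X_M(V)$ agree at $t=0$ and are at distance at least $\eta$ in $\mathcal K$. This set is closed by Lemma~\ref{compact}. It contains no trap equal to $\Lambda+|x|^2$ outside a compact set. Indeed, a smooth potential with bounded derivatives of all orders $\ge2$ satisfies the short-time dispersive estimate \cite{Fujiwara}, and hence the local Strichartz estimates. The difference $w$ of two solutions that agree at an endpoint of a short interval $I$ then obeys
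\[
\|w\|_{L^{8/d}(I;L^4)}\le CM|I|^{1-d/4}\|w\|_{L^{8/d}(I;L^4)},
\]
so it vanishes. Such traps, with $\Lambda$ arbitrary, are dense in $\cV$ and in $\cV(V_*,B)$. Taking $M,1/\eta\in\mathbb N$ gives uniqueness for a generic trap.

Restarting the solution at time $t$ now gives $E(u_0)\le E(u(t))$, so $E$ is conserved. Together with weak continuity in $\Sigma_V$ and continuity in $L^2\cap L^4$, this gives continuity in $\Sigma_V$. Continuity of the flow follows from compactness and uniqueness.
\end{proof}

\subsection{General strategy}

With $\langle f,g\rangle_*=\int f\bar g\,e^{-|x|^2}dx$, define
\[
D(u)=\int_0^1\Big(\|u(t)\|_*^2\,\|u(0)\|_*^2-|\langle u(t),u(0)\rangle_*|^2\Big)dt .
\]
This function is continuous and nonnegative on $\mathcal K$, and vanishes on standing waves. Conversely, if $u\in X(V)$ and $D(u)=0$, then $u(t)=z(t)u(0)$ on $[0,1]$ with $|z|=1$, and the equation gives $u(0)\in\cS$.

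Fix $M,\eta>0$. Call an admissible potential \emph{persistent} if $X(V)$ carries a stationary measure $\mu$ with $\int D\,d\mu\ge\eta$. By Lemma~\ref{compact}, persistence passes to limits $V_k\rightsquigarrow V$. The main step is the following.

\begin{proposition}\label{key}
Let $V_0$ be a trap, and suppose that $V_0\ge\Lambda>0$ for $|x|\ge R$. There is a non-persistent trap which equals $V_0$ for $|x|\le R$ and is at least $\Lambda$ for $|x|\ge R$.
\end{proposition}

We use only that $D$ is continuous and vanishes on standing waves. After the scaling $u\mapsto Lu(L^2t,Lx)$, $V\mapsto L^2V(Lx)$, with corresponding changes of $M$, $\Lambda$ and $D$, we may therefore take $R=1/2$. Throughout sections \ref{sec4} and \ref{sec5} we assume, for contradiction:
\begin{equation}\label{H}
\text{every trap equal to $V_0$ for $|x|\le\tfrac12$ and at least $\Lambda$ elsewhere is persistent.}
\end{equation}
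Let $\cW$ be the set of $W\in C^\infty(\overline\Omega)$ equal to $V_0$ for $|x|\le\frac12$ and at least $\Lambda$ elsewhere.

The \emph{spectrum} of a function of time $q$ is the support of $\hat q(\omega)=\int q(t)e^{i\omega t}dt$. We use three classes of bounded continuous functions of time:
\begin{itemize}
\item $\cC_1$ consists of those with spectrum in $(-\infty,\Lambda]$;
\item $\cC_2$ consists of the elements of $\cC_1$ with constant modulus;
\item $\cC_3$ consists of the elements of $\cC_1$ of the form $ae^{-i\omega t}$.
\end{itemize}
Each is closed under scalar multiplication and under bounded, locally uniform limits. We deduce from \eqref{H}, successively for $j=1,2,3$, the statement
\begin{quote}
$(\mathrm S_j)$\quad For every $W\in\cW$ there is $u\in X(W)$ with $D(u)\ge\eta$ whose normal derivative satisfies $\partial_nu(\cdot,x)\in\cC_j$ for all $x\in S$.
\end{quote}
For $(\mathrm S_1)$, we let the wave leak through a high wall into a region with continuous spectrum. A stationary measure cannot sustain a leak, so the frequencies above $\Lambda$ are absent at the wall. For $(\mathrm S_2)$ and $(\mathrm S_3)$, we put an inverse-square singularity at a point of the wall. Near it, nonlinear terms of different degrees have different orders of vanishing, so each must satisfy the spectral restriction separately. This replaces the Titchmarsh theorem. Finally, $(\mathrm S_3)$ contradicts unique continuation.

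The use of Baire's theorem with approximating operators of a different spectral type follows Simon \cite{Simon}. That a geometric singularity forces radiation is a known principle in linear scattering \cite{BPS}.

\section{Leaking traps: one-sided spectra \& regularity}\label{sec4}

\subsection{A weakly transparent wall}

Let $W\in\cW$ and $u\in X(W)$. For a Schwartz function $\kappa(t)$, the equation and elliptic regularity give $\int\kappa u\,dt\in H^2(\Omega)$. Thus $\partial_nu$ is a tempered distribution in $t$ with values in $L^2(S)$. We call $u$ \emph{one-sided} if the spectrum of $\partial_nu$ lies in $(-\infty,\Lambda]$.

\begin{lemma}\label{leak}
For every $W\in\cW$ there is a one-sided $u\in X(W)$ with $D(u)\ge\eta$.
\end{lemma}

\begin{proof}
Write $x=r\theta$. For large $\nu$, let
\[
V_\nu=W\quad\text{in }\Omega,\qquad V_\nu=\Lambda+\frac{\nu^2+(d-1)(3-d)/4}{r^2}\quad\text{for }r\ge1 .
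\]
Smoothing the jump and adding a small confining term outside $\Omega$ exhibits $V_\nu$ as a limit of traps covered by \eqref{H}. So $X(V_\nu)$ carries a stationary measure $\mu_\nu$ with $\int D\,d\mu_\nu\ge\eta$. We denote its expectation by $\EE$. Constants $C$ are independent of $\nu$.

\emph{Step 1: decay.} We use a virial estimate in the spirit of Tao \cite{Tao}, with $\nu$ in the role of a high dimension. For $r>1$, the function $v=r^{(d-1)/2}u$ solves
\[
i\partial_tv=-\partial_r^2v+r^{-2}(\nu^2-\Delta_S)v+\Lambda v+|u|^2v .
\]
Put $m=\nu+5$ and, for $0<\delta<1/\nu$,
\[
h=r^m(1+\delta r)^{-m-2},\qquad g=\chi_0(\nu(r-1))\sqrt h,\qquad b(r)=\int_1^rg^2 .
\]
Here $\chi_0$ is smooth, vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. The function $b$ and its derivatives are bounded. The virial identity, justified by mollification because $u\in L^\infty H^1$ and $(i\partial_t+\Delta)u\in L^\infty L^2$, reads
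\begin{align*}
\frac d{dt}\im\int b\,\bar v\,\partial_rv\,dr\,d\theta=\int\Big[&2b'|\partial_rv|^2-\tfrac12b'''|v|^2+\frac{2b}{r^3}\big(\nu^2|v|^2+|\nabla_Sv|^2\big)\\
&+\tfrac12\Big(b'+\frac{d-1}rb\Big)|u|^2|v|^2\Big]dr\,d\theta .
\end{align*}
The first two terms on the right integrate to $\int2|\partial_r(gv)|^2+(gg''-g'^2)|v|^2$. Integrating over $0\le t\le1$ and using stationarity, we obtain
\begin{equation}\label{vir}
\EE\int\Big(gg''-g'^2+\frac{2\nu^2b}{r^3}\Big)|u|^2+\tfrac12g^2|u|^4\,dx\le0 .
\end{equation}

Let $r\ge1+3/\nu$. Then $gg''-g'^2=\frac12h(\log h)''\ge-mh/(2r^2)$. Since $h/r^m$ decreases and $e^{-2}<\frac14$, for large $\nu$ we also have
\[
b\ge\frac{rh}{m+1}\Big(1-\Big(\frac{1+1/\nu}r\Big)^{m+1}\Big)\ge\frac{3rh}{4(m+1)} .
\]
Hence the bracket in \eqref{vir} is at least $\nu h/(2r^2)$. In the layer $1<r<1+3/\nu$ the bracket is at least $-C\nu^2$, while the bound on $Q_{V_\nu}$ gives $\int_{\rm layer}\nu^2|u|^2+|u|^4\le C$. Letting $\delta\to0$, and then using the Cauchy--Schwarz inequality, we find
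\begin{equation}\label{decay}
\EE\int_{r>1}\nu r^{\nu+3}|u|^2+r^{\nu+5}|u|^4\,dx\le C,\qquad\EE\int_{r>1}r^{\nu+4}|u|^3dx\le C\nu^{-1/2}.
\end{equation}

\emph{Step 2: test functions.} Fix a spherical harmonic $Y$ of degree $l$ and $\varphi\in C_c^\infty((\Lambda,\infty))$. Put $a=\nu^2+l(l+d-2)$, so that $\sqrt a\le\nu+1$ for large $\nu$. For $\omega\in\operatorname{supp}\varphi$ put $k=\sqrt{\omega-\Lambda}$, and solve
\[
\psi_\omega''=(a/r^2-k^2)\psi_\omega,\qquad\psi_\omega(1)=1,\quad\psi_\omega'(1)=0 .
\]
If $y''=(a/r^2-k^2)y+f$, then $e=(y'^2+(k^2+a/r^2)y^2)^{1/2}$ satisfies
\[
e'\le\min\Big(\frac{\sqrt a}r,\frac a{kr^2}\Big)e+|f|,\qquad|y|\le\min\Big(\frac r{\sqrt a},\frac1k\Big)e .
\]
Apply this to $\partial_\omega^j\psi_\omega$ for $j=0,1,2$. We get $|\partial_\omega^j\psi_\omega|\le Cr^{\sqrt a+1+j}$, and also $|\partial_\omega^j\psi_\omega|+|\partial_\omega^j\psi_\omega'|\le C_\nu r^j$. Therefore
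\[
\Psi(t,x)=r^{-(d-1)/2}\,Y(\theta)\int\varphi(\omega)\psi_\omega(r)e^{-i\omega t}d\omega
\]
solves $(i\partial_t+\Delta-V_\nu)\Psi=0$ for $r>1$, with
\[
|\Psi|\le\frac{Cr^{\nu+4}}{1+t^2},\qquad|\Psi|+|\partial_r\Psi|\le\frac{C_\nu r^2}{1+t^2}.
\]
Extend $\Psi$ to $\Omega$ by replacing $\psi_\omega$ with a fixed smooth cutoff equal to $1$ near $r=1$ and to $0$ near $r=0$. The extension is $C^{1,1}$ across $S$ and does not depend on $\nu$ inside $\Omega$. Hence
\[
G(u)=\int_\R\int_\Omega u\,\overline{(i\partial_t+\Delta-W)\Psi}-|u|^2u\,\overline\Psi\ dx\,dt
\]
is a continuous function on $\mathcal K$ which is independent of $\nu$.

Test the equation against $\Psi$, cut off at a large radius. By \eqref{decay} and the second bound on $\Psi$, the cutoff errors tend to zero in expectation. Thus, $\mu_\nu$-almost surely,
\[
G(u)=\int_\R\int_{r>1}|u|^2u\,\overline\Psi\,dx\,dt,\qquad\text{and so}\qquad\EE|G|\le C\nu^{-1/2}.
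\]

\emph{Step 3: the limit.} As $\nu\to\infty$, we have $V_\nu\rightsquigarrow W$. A weak limit $\mu$ of the $\mu_\nu$ is carried by $X(W)$, and its support contains some $u$ with $D(u)\ge\eta$. For every $Y$ and $\varphi$, the function $G$ vanishes on this support. By Green's formula, $G(u)=-\int_\R\int_S\partial_nu\,\overline\Psi$. Since $\Psi=Y\int\varphi(\omega)e^{-i\omega t}d\omega$ on $S$, the solution $u$ is one-sided.
\end{proof}

\subsection{Regularity of one-sided solutions}

We need estimates that survive the insertion of a singularity. Fix a transcendental number $\beta\in(1,2)$, and set
\[
\gamma=\frac{d-2}2,\qquad\lambda=(\beta+\gamma)^2-(1+\gamma)^2>0 .
\]
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $p\in S$, $0<\eps<\frac14$ and $\delta\ge0$, put
\[
Z_{\eps,\delta}(x)=\frac{\lambda\,\chi(|x-p|/\eps)}{|x-p|^2+\delta}.
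\]
In this subsection $Z$ is either $0$ or one of the $Z_{\eps,\delta}$, and $P=i\partial_t+\Delta-Z$. If $w\in L^\infty H^1_0$ and $Pw\in L^\infty L^2$, then $\partial_nw$ is defined as before on $S\setminus\{p\}$. One-sidedness refers to this trace.

The function $\zeta(t)=(\cosh1-\cos t)/(1+t^2)$ is comparable to $(1+t^2)^{-1}$ and satisfies $|\zeta'|\le C\zeta$. It is entire of exponential type one, so its spectrum lies in $[-1,1]$. For $\tau\ge1$, define
\[
\varrho_s=\zeta(t-s)e^{\tau|x-p|^2/2},\qquad[w]_0=\sup_s\|\varrho_sw\|_{L^2(\R\times\Omega)},\qquad[w]_1=\sup_s\|\nabla(\varrho_sw)\|_{L^2(\R\times\Omega)}.
\]
For fixed $\tau$, the norm $[w]_1$ is equivalent to $\sup_s\|w\|_{L^2((s,s+1);H^1_0)}$. By Sobolev's inequality,
\begin{equation}\label{mult}
[aw]_0\le C\|a\|_{L^\infty L^3}[w]_1,\qquad\text{with $C$ independent of $\tau$.}
\end{equation}
Let $\Pi$ be the orthogonal projection on the time frequencies $|\omega|\le5\tau^2$.

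\begin{lemma}\label{carl}
There is $\tau_0=\tau_0(\Lambda)$ such that, for $\tau\ge\tau_0$, every one-sided $w\in L^\infty H^1_0$ with $Pw\in L^\infty L^2$ satisfies
\begin{equation}\label{carleman}
[w]_1\le\tau^{-1/2}[Pw]_0+2\sup_s\|\nabla\Pi(\varrho_sw)\|_{L^2(\R\times\Omega)} .
\end{equation}
If $\partial_nw=0$, the last term can be omitted.
\end{lemma}

\begin{proof}
Let $y=x-p$. Let $f$ and $F$ be the time Fourier transforms, at frequency $\omega$, of $\varrho_sw$ and $\varrho_sPw+i(\partial_t\varrho_s)w$. For almost every $\omega$ we have $f\in H^1_0$ and $F=L_+f-L_-f\in L^2$, where
\[
L_+=\Delta+\omega+\tau^2|y|^2-Z,\qquad L_-=\tau(2y\cdot\nabla+d).
\]

If $\omega>\Lambda+1$, then $f$ and $\partial_nf$ vanish on $S\setminus\{p\}$. Integration by parts and $y\cdot\nabla Z\le0$ give
\[
\|F\|^2\ge-2\re\langle L_+f,L_-f\rangle=\int4\tau|\nabla f|^2+\big(4\tau^3|y|^2-2\tau\,y\cdot\nabla Z\big)|f|^2\ge4\tau\|\nabla f\|^2 .
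\]
To justify this near $p$, integrate over $|y|>\sigma$. The extra boundary terms are bounded by a constant times $\sigma\int_{|y|=\sigma}(|\nabla f|^2+|f|^2/|y|^2)$. They vanish along a sequence $\sigma\to0$, because this integrand is integrable on $\Omega$ by Hardy's inequality. If $\partial_nw=0$, the same computation applies to all $\omega$.

If $\omega<-5\tau^2$, then $|y|\le2$ gives
\[
\|F\|\,\|f\|\ge-\re\langle F,f\rangle\ge\|\nabla f\|^2+\tau\|f\|^2\ge2\sqrt\tau\,\|\nabla f\|\,\|f\|.
\]

In both cases $2\sqrt\tau\|\nabla f\|\le\|F\|$. Apply Plancherel's theorem. For large $\tau$, the term containing $\partial_t\varrho_s$ is absorbed by Poincar\'e's inequality.
\end{proof}

The lemma says that the low time frequencies control the high ones. Deriving analyticity from such a property goes back to Hale and Raugel \cite{HR}; see \cite{Loyola} for the Schr\"odinger equation.

\begin{lemma}\label{reg}
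Let $W\in\cW$, and let $u\in X(W+Z)$ be one-sided. With constants independent of $u$ and $Z$,
\begin{equation}\label{bounds}
\sup_t\|\partial_t^ku(t)\|_{H^1}\le C^{k+1}k!,\qquad|\partial_t^ku(t,x)|\le C_k(1-|x|)\qquad(k\ge0).
\end{equation}
Each $\partial_t^ku(t)$ is bounded, uniformly in $t$, $u$ and $Z$, in $C^{1,1/2}$ on compact subsets of $\overline\Omega\setminus\{p\}$. If $Z=0$, this holds on $\overline\Omega$.
\end{lemma}

\begin{proof}
Write $Pu=F(u)$, where $F(u)=Wu+|u|^2u$. Let $T_K$ be the time multiplier with symbol $\chi(|\omega|/2K)$. The spectrum of $F(T_Ku)$ lies in $[-6K,6K]$, so
\[
P(1-T_{8K})u=(1-T_{8K})\big(F(u)-F(T_Ku)\big).
\]
When $8K-1>5\tau^2$, the last term of \eqref{carleman} vanishes for $w=(1-T_{8K})u$. The operators $T_K$ are uniformly bounded on $L^\infty H^1_0$ and for $[\,\cdot\,]_0$. Thus \eqref{mult} gives
\[
[(1-T_{8K})u]_1\le C\tau^{-1/2}[(1-T_K)u]_1 .
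\]
Iterating, and using that $\tau$ is arbitrary, we see that $\sup_s\|(1-T_K)u\|_{L^2((s,s+1);H^1)}$ decays faster than every power of $K$. Hence every $\partial_t^ku$ is bounded in $L^\infty H^1_0$.

Now fix $\tau$ so large that the term $F'(u)w$ can be absorbed in \eqref{carleman}. For $k\ge1$,
\[
P\partial_t^ku=F'(u)\partial_t^ku+R_k,\qquad R_k=\sum_{\substack{k_1+k_2+k_3=k\\ k_1,k_2,k_3<k}}\frac{k!}{k_1!k_2!k_3!}\,\partial_t^{k_1}u\,\partial_t^{k_2}u\,\partial_t^{k_3}\bar u .
\]
Put $m_k=[\partial_t^ku]_1$. Since $\Pi\partial_t$ is bounded, \eqref{carleman} applied to this equation and to its time derivative gives
\[
m_k\le C[R_k]_0+Cm_{k-1},\qquad m_{k+1}\le C[\partial_tR_k]_0+Cm_k .
\]
The sum $m_k+m_{k+1}$ controls $\|\partial_t^ku\|_{L^\infty H^1}$. So the numbers $b_k=(m_k+m_{k+1})/k!$ satisfy $b_k\le Cb_{k-1}+C\sum b_{k_1}b_{k_2}b_{k_3}$, over the same indices. The series $\sum_{k\ge1}b_kz^k$ is therefore majorized by the solution of
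\[
B=Cz(b_0+B)+C(3b_0B^2+B^3),\qquad B(0)=0,
\]
which is analytic by the implicit function theorem. This proves the first bound.

Finally, $w=\partial_t^ku(t)$ solves $(-\Delta+Z)w=g$ with $g=i\partial_t^{k+1}u-\partial_t^kF(u)$, which is bounded in $L^2$. Since $Z\ge0$, Kato's inequality gives $|w|\le(-\Delta_{\rm Dir})^{-1}|g|$, and this is bounded because $d\le3$. This holds for all $k$, so $g$ is bounded too. The same inequality then gives $|w|\le C_k(1-|x|^2)$. The H\"older bounds follow from local $W^{2,q}$ estimates.
\end{proof}

Lemmas~\ref{leak} and \ref{reg} prove $(\mathrm S_1)$.

\section{Singular traps: reduction to a single frequency}\label{sec5}

\subsection{Expansion at a singular point}

Let $W\in\cW$, and let $u\in X(W+Z_{\eps,0})$ be one-sided. Choose a M\"obius map $\Theta$ from $\{y_d>0\}$ onto $\Omega$ with $\Theta(0)=p$, whose conformal factor $J$ satisfies $J(0)=1$. Then $|\Theta(y)-p|^2=J(y)|y|^2$. From now on $y=r\theta$, with $\theta$ in the upper hemisphere $S_+$. The function $v=J^\gamma\,u\circ\Theta$ satisfies
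\begin{equation}\label{flat}
\Delta v=\frac{\lambda J\chi(\sqrt J\,r/\eps)}{r^2}\,v+J^2(W\circ\Theta-i\partial_t)v+J^{2-2\gamma}|v|^2v .
\end{equation}
On $\{y_d=0\}\setminus\{0\}$ we have $v=0$ and $\partial_{y_d}v=-J^{\gamma+1}(\partial_nu)\circ\Theta$. For small $r$, the equation becomes
\begin{equation}\label{model}
\Big(\Delta-\frac\lambda{r^2}\Big)v=\frac{\lambda(J-1)}{r^2}\,v+J^2(W\circ\Theta-i\partial_t)v+J^{2-2\gamma}|v|^2v .
\end{equation}

The Dirichlet eigenvalues of $-\Delta_S$ on $S_+$ are $l(l+2\gamma)$, $l\ge1$. The first is simple, with eigenfunction $\theta_d$. The corresponding bounded homogeneous solutions of $(\Delta-\lambda/r^2)v=0$ have degrees
\[
\beta_l=-\gamma+\sqrt{\lambda+(l+\gamma)^2},\qquad\beta_1=\beta .
\]
Since $\lambda$ is transcendental, the radicands are distinct primes of $\mathbb Q[\lambda]$. Hence $1,\beta_1,\beta_2,\dots$ are linearly independent over $\mathbb Q$. Let
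\[
\mathcal E=\{\beta_{l_1}+\dots+\beta_{l_{2n+1}}+j:\ n\ge0,\ l_i\ge1,\ j\in\mathbb Z,\ j\ge2n\}.
\]
This set is locally finite and contains no integer. Each element has only one such representation, up to the order of the $l_i$. The following expansion is of Kondrat'ev type \cite{Kondratev}.

\begin{lemma}\label{expand}
For every integer $A\ge2$, as $r\to0$,
\begin{equation}\label{exp}
v(t,r\theta)=\sum_{\mu\in\mathcal E,\ \mu<A}r^\mu\Phi_\mu(t,\theta)+O(r^A).
\end{equation}
The $\Phi_\mu$ vanish on the equator, and all their time derivatives are bounded in $C^1(\overline{S_+})$. The remainder estimate is uniform in $t$, and remains true after applying $\partial_t^k$ or $r\nabla\partial_t^k$.
\end{lemma}

\begin{proof}
For $A=1$ the expansion holds, without the gradient estimate, by \eqref{bounds}. Assume that it holds in this form for some $A$. By Taylor expansion of $J$ and $W\circ\Theta$, the right side of \eqref{model} equals
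\[
\sum r^{\mu-2}f_\mu(t,\theta)+O(r^{A-1}),
\]
where the sum runs over those $\mu\in\mathcal E$ with $\mu<A+1$ that differ from all the $\beta_l$. For these $\mu$, the Dirichlet problem
\begin{equation}\label{angular}
\big(\Delta_S+\mu(\mu+2\gamma)-\lambda\big)\Phi_\mu=f_\mu
\end{equation}
is uniquely solvable. The difference $w=v-\sum r^\mu\Phi_\mu$ is $O(r)$ and satisfies $(\Delta-\lambda/r^2)w=O(r^{A-1})$.

Project $w$ on each of the finitely many angular eigenfunctions with $\beta_l<A+1$. Solving the resulting Euler equation shows that this component is a multiple of $r^{\beta_l}$, up to $O(r^{A+1})$. Let $\rho(r)$ be the $L^2(S_+)$ norm of the remaining part of $w$, and let $\beta_*$ be the least $\beta_l$ above $A+1$. In distributions,
\[
\rho''+\frac{d-1}r\rho'-\frac{\beta_*(\beta_*+2\gamma)}{r^2}\rho\ge-Cr^{A-1},\qquad\rho(0)=0 .
\]
The maximum principle gives $\rho\le C'r^{A+1}$. Elliptic estimates on dyadic half-annuli give the corresponding pointwise and gradient bounds. These operations are linear and bounded, so they apply equally to time derivatives. This proves \eqref{exp} for $A+1$.
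\end{proof}

The leading coefficient has the form $\Phi_\beta=c(t)\theta_d$. We call $c$ the \emph{amplitude} of $u$ at $p$.

\begin{lemma}\label{upgrade}
Let $j\in\{1,2\}$. If $\partial_nu(\cdot,x)\in\cC_j$ for all $x\in S\setminus\{p\}$, then $c\in\cC_{j+1}$.
\end{lemma}

\begin{proof}
Along a fixed ray in $\{y_d=0\}$, Lemma~\ref{expand} expands $\partial_{y_d}v$ in the powers $r^{\mu-1}$, uniformly in $t$. The class $\cC_1$ is a vector space closed under uniform limits. By induction on $\mu$, every coefficient of this expansion belongs to $\cC_1$.

Consider the exponents $\mu_n=(2n+1)\beta+2n$. None of $\mu_n-1,\mu_n-2,\dots$ lies in $\mathcal E$, so the linear terms of \eqref{model} do not contribute to $f_{\mu_n}$. The cubic term contributes only through exponents $\mu_{n_1},\mu_{n_2},\mu_{n_3}$ with $n_1+n_2+n_3=n-1$, and with $J$ replaced by $J(0)=1$. By induction,
\[
\Phi_{\mu_n}=|c|^{2n}c\ \pi_n(\theta_d),
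\]
where $\pi_0(s)=s$, and $\pi_n$ is the solution, vanishing on the equator, of
\begin{equation}\label{rec}
\big(\Delta_S+\mu_n(\mu_n+2\gamma)-\lambda\big)\pi_n=\sum_{n_1+n_2+n_3=n-1}\pi_{n_1}\pi_{n_2}\pi_{n_3}.
\end{equation}
The coefficient of $r^{\mu_n-1}$ in $\partial_{y_d}v$ is thus $\pi_n'(0)|c|^{2n}c$. Appendix~\ref{app} shows that $\pi_n'(0)\ne0$. Therefore
\[
|c|^{2n}c\in\cC_1\qquad\text{for all }n\ge0 .
\]
By the Weierstrass theorem, $f(|c|^2)c\in\cC_1$ for every continuous $f$. After multiplication by $e^{i\Lambda t}$, an element of $\cC_1$ is the boundary value of a bounded holomorphic function in the upper half-plane. It cannot vanish on an interval without vanishing identically. If $|c(t_1)|<|c(t_2)|$, we contradict this by choosing $f=0$ near $|c(t_1)|^2$ and $f(|c(t_2)|^2)=1$. Hence $c\in\cC_2$.

Now let $j=2$. The cubic term does not contribute to the exponents $\beta+1$ and $\beta+2$. From \eqref{angular},
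\[
\Phi_{\beta+1}=c\,A_1(\theta),\qquad\Phi_{\beta+2}=c\,A_2(\theta)-\frac{i\dot c\,\theta_d}{4(\beta+\gamma+1)},
\]
where $A_1$ and $A_2$ are real and independent of $t$. By linear independence, only the exponents $\beta,\beta+1,\beta+2$ contribute to the coefficient of $r^{2\beta}$ in $|\partial_{y_d}v|^2$. This coefficient is
\[
C_0|c|^2-\frac{\re(i\bar c\dot c)}{2(\beta+\gamma+1)}
\]
for a constant $C_0$. It is independent of $t$, because $|\partial_{y_d}v|^2$ is. Since $|c|$ is constant, either $c=0$ or the phase of $c$ is affine. Hence $c\in\cC_3$.
\end{proof}

\subsection{Removing the singularity}

\begin{lemma}\label{shrink}
Let $u_\eps\in X(W+Z_{\eps,0})$ be one-sided, with amplitudes $c_\eps$, and suppose that $u_\eps\to u$ in $\mathcal K$ along a sequence $\eps\to0$. There is a constant $h_\infty>0$ such that
\[
\eps^{\beta-1}c_\eps(t)\longrightarrow-\partial_nu(t,p)/h_\infty,
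\]
boundedly and locally uniformly in $t$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{compact} and \ref{reg}, $u\in X(W)$, and the convergence holds in $C^1$ on compact subsets of $\R\times(\overline\Omega\setminus\{p\})$. So $u$ is one-sided, and hence bounded in $C^{1,1/2}(\overline\Omega)$. Let $a_\eps(t,r)$ and $a(t,r)$ be the coefficients of $\theta_d$ in the angular eigenfunction expansions of $v_\eps$ and $v$. Then
\begin{equation}\label{alim}
a(t,r)/r\to-\partial_nu(t,p)\quad\text{as }r\to0,\text{ uniformly in }t .
\end{equation}

On a fixed neighborhood of $0$ we have $|J\chi(\sqrt Jr/\eps)-\chi(r/\eps)|\le Cr$ and $|v_\eps|+|\partial_tv_\eps|\le Cr$, uniformly in $\eps$. Hence \eqref{flat} gives
\[
a_\eps''+\frac{d-1}ra_\eps'-\frac{d-1+\lambda\chi(r/\eps)}{r^2}a_\eps=f_\eps,\qquad|f_\eps|\le C .
\]
Let $h$ solve the homogeneous equation with $\eps=1$, and equal $r^\beta$ near $0$. It is positive and increasing, and for $r\ge1$ it is a combination of $r$ and $r^{1-d}$. Thus $h(r)/r\to h_\infty>0$ as $r\to\infty$, and $h\ge C^{-1}\min(r^\beta,r)$. With $h_\eps(r)=\eps h(r/\eps)$,
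\[
\big(r^{d-1}h_\eps^2\,(a_\eps/h_\eps)'\big)'=r^{d-1}h_\eps f_\eps .
\]
By Lemma~\ref{expand}, the quantity differentiated on the left vanishes at $r=0$, and $a_\eps/h_\eps\to\eps^{\beta-1}c_\eps$ there. One integration gives $|(a_\eps/h_\eps)'|\le Cr/h_\eps$. Since $\beta<2$, a second gives
\[
\Big|\frac{a_\eps(t,r)}{h_\eps(r)}-\eps^{\beta-1}c_\eps(t)\Big|\le C(r+\eps).
\]
Let $\eps\to0$, then $r\to0$, and use \eqref{alim}.
\end{proof}

\begin{lemma}\label{induct}
For $j\in\{1,2\}$, $(\mathrm S_j)$ implies $(\mathrm S_{j+1})$.
\end{lemma}

\begin{proof}
We first prove the following for finite sets $\Gamma\subset S$: \emph{for every $W\in\cW$, the solution in $(\mathrm S_j)$ can be chosen with $\partial_nu(\cdot,x)\in\cC_{j+1}$ for all $x\in\Gamma$.} The empty set is covered by $(\mathrm S_j)$.

Suppose that the claim holds for $\Gamma$, and let $p\in S\setminus\Gamma$ and $W\in\cW$. For $\delta>0$ we have $W+Z_{\eps,\delta}\in\cW$, so the claim provides a solution $u_{\eps,\delta}$ for this potential. Along subsequences, let $\delta\to0$ and then $\eps\to0$. We obtain $u_\eps\in X(W+Z_{\eps,0})$, and then $u\in X(W)$. The inequality $D\ge\eta$ passes to both limits. By Lemma~\ref{reg}, so do all the conditions on the normal derivative at points of $S\setminus\{p\}$. Lemma~\ref{upgrade} gives $c_\eps\in\cC_{j+1}$, and Lemma~\ref{shrink} gives $\partial_nu(\cdot,p)\in\cC_{j+1}$. This proves the claim for $\Gamma\cup\{p\}$.

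Now fix $W$, let $\Gamma$ increase to a dense subset of $S$, and take a limit of the corresponding solutions. By Lemma~\ref{reg} with $Z=0$, the limit has $\partial_nu(\cdot,x)\in\cC_{j+1}$ on this dense set. By continuity in $x$, which is uniform in $t$, the same holds on all of $S$.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

We have deduced $(\mathrm S_3)$ from \eqref{H}. Choose $W\in\cW$ constant near $S$, let $u$ be the solution given by $(\mathrm S_3)$, and put $q=\partial_nu$.

We first show that $q$ is real analytic on $\R\times S$. By \eqref{bounds}, $u$ and $\bar u$ extend to holomorphic functions $U$ and $U^*$ of $t+is$ in a strip, with values in $H^1_0(\Omega)$. Holomorphic functions are harmonic, so
\begin{align*}
(\partial_t^2+\partial_s^2+\Delta)U&=-i\partial_tU+WU+U^2U^*,\\
(\partial_t^2+\partial_s^2+\Delta)U^*&=i\partial_tU^*+WU^*+(U^*)^2U .
\end{align*}
The right sides take values in $L^2(\Omega)$, so $U$ and $U^*$ take values in $H^2(\Omega)\subset L^\infty$. They are then smooth up to the boundary by elliptic regularity. Morrey's theorem \cite{Morrey} states that a smooth solution of an analytic strongly elliptic system, with zero Dirichlet data on an analytic piece of the boundary, is analytic up to that piece. It applies near $S$, where $W$ is constant. Thus $q$ is analytic.

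Suppose that $q(t,x_0)=ae^{-i\omega t}$ with $a\ne0$ for some $x_0$. For $x$ near $x_0$ we have $\sup_t|q(t,x)-q(t,x_0)|<|a|$. Since $q(\cdot,x)\in\cC_3$, this forces it to have the same frequency $\omega$. By analyticity, $i\partial_tq=\omega q$ on all of $\R\times S$. If $q=0$, this identity holds with any $\omega$.

For $t_0\in\R$, the function $w=u(\cdot+t_0)-e^{-i\omega t_0}u$ therefore has $\partial_nw=0$. It is a difference of two solutions, so $|(i\partial_t+\Delta)w|\le g|w|$ with $g\in L^\infty L^3$. Lemma~\ref{carl} and \eqref{mult} give $[w]_1\le C\tau^{-1/2}[w]_1$ for all large $\tau$. Hence $w=0$ for every $t_0$, and $u$ is a standing wave. This contradicts $D(u)\ge\eta$. So \eqref{H} is false, and Proposition~\ref{key} is proved. \qed

\section{Condensation and dual-cascade behavior}

\begin{proof}[Proof of Theorem~\ref{main}]
For given $M$ and $\eta$, the persistent traps form a closed subset of $\cV$, by Lemma~\ref{compact}. Given $V_0$, take $\Lambda$ large and then $R$ large in Proposition~\ref{key}. The resulting non-persistent trap is arbitrarily close to $V_0$ and agrees with it on an arbitrarily large ball. Let $\cG$ consist of the traps given by Proposition~\ref{wp} that are non-persistent for all $M,1/\eta\in\mathbb N$. It has the stated density properties, and (i) holds.

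For (ii), condition the invariant measure on an invariant set $\{N+E\le M\}$ of positive measure. The map sending data to solutions turns it into a stationary measure $\mu$ on $X_M(V)$. Since $V\in\cG$, we have $\int D\,d\mu=0$. Hence $u(0)\in\cS$ almost surely. Let $M\to\infty$.

For (iii), the set $K=\{f:\ N(f)=N,\ E(f)\le E\}$ is compact in $L^2$, and the flow is continuous on it. If \eqref{avg} failed, there would be solutions $u_k$ in $K$ and times $T_k\to\infty$ for which the averages stay bounded away from zero. A weak limit of the measures $T_k^{-1}\int_0^{T_k}\delta_{u_k(t)}dt$ would be an invariant probability measure on $K$ not carried by $\cS_{N,E}$. The $L^2$ and $\Sigma_V$ topologies have the same Borel sets on $K$, so this contradicts (ii).
\end{proof}

The remaining facts about standing waves are standard, and hold in every trap.

\begin{lemma}\label{levels}
For $N>0$, there are finitely many levels below any given energy. The ground state is unique up to phase, and $E_1(N)\ge\omega_1N-C_VN^2$.
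\end{lemma}

\begin{proof}
On $\cS_{N,E}$ the frequency $\omega$ is bounded, so $(-\Delta+V)\phi$ is bounded in $L^2$. The pairs $(\phi,\omega)$ therefore form a compact subset of $\Sigma_V\times\R$. They are critical points of the polynomial functional $E(\phi)-\omega(N(\phi)-N)$ on this real Hilbert space, and its Hessian is a compact perturbation of an isomorphism. Near a critical point, Lyapunov--Schmidt reduction identifies the critical values with those of a real analytic function of finitely many variables. Such a function is locally constant on its critical set, by the \L ojasiewicz gradient inequality. Compactness gives the first assertion.

A minimizer $\phi_N$ exists by compactness and can be taken positive. Suppose that a profile $\phi$ is a lowest eigenfunction of $-\Delta+V+|\phi|^2$, as is the case for $\phi_N$. For $N(f)=N$, the identity
\[
E(f)-E(\phi)=\big\langle(-\Delta+V+|\phi|^2-\omega)f,f\big\rangle+\tfrac12\int\big(|f|^2-|\phi|^2\big)^2
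\]
shows that $\phi$ is the unique minimizer up to phase. Every other profile therefore has $\omega\ge\omega_1$, by the min-max principle. Its energy is $\omega N-\frac12\int|\phi|^4$. If this is at most $\omega_1N$, Sobolev's inequality gives $\int|\phi|^4\le C_VN^2$. The bound on $E_1$ follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{cond} and \ref{casc}]
A bounded nonnegative function whose time averages tend to zero tends to zero along a set of density one. Hence \eqref{avg} gives $\lim^*\dist_{L^2}(u(t),\cS_{N,E})=0$.

If $E<E_1(N)$, then $\cS_{N,E}=\{e^{i\vartheta}\phi_N\}$. For the two-mode datum, $E/N$ tends to a limit strictly below $\omega_1$ as $\eps\to0$, so $E<E_1(N)$ for small $\eps$ by Lemma~\ref{levels}. This proves Theorem~\ref{cond}.

For Theorem~\ref{casc}, take any sequence $t_k\to\infty$ in the same set of times. Along a subsequence, $u(t_k)\to\phi\in\cS_{N,E}$ in $L^2$, and hence in $L^4$. Since $E(\phi)\le E_-$,
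\begin{align*}
\sum_{n\ge n_0}\omega_n|\alpha_n(t_k)|^2&=E-\tfrac12\|u(t_k)\|_{L^4}^4-\sum_{n<n_0}\omega_n|\alpha_n(t_k)|^2\\
&\longrightarrow E-\tfrac12\|\phi\|_{L^4}^4-\sum_{n<n_0}\omega_n|\langle\phi,e_n\rangle|^2\ \ge\ E-E(\phi)\ \ge\ E-E_- .
\end{align*}
This proves \eqref{tail}. For $\xi>1/2$ it gives $\liminf^*\|u(t)\|_\xi^2\ge\omega_{n_0}^{2\xi-1}(E-E_-)$, and $n_0$ is arbitrary.
\end{proof}

\section{Discussion and Conclusions}

The separation of particle number and energy found in the solvable systems of \cite{BG} also takes place in the Gross--Pitaevskii equation, with the same threshold $\xi=1/2$ for the growth of norms. In a generic trap it requires no preparation of the data. The proof suggests evaporation as the mechanism: particles promoted to a height $\Lambda$ can carry the excess energy while their total number is at most $E/\Lambda$.

The results have three limitations. First, they give no rate and allow an exceptional set of times of density zero, whereas the condensation in \cite{BG} occurs in finite time. Second, the traps are not explicit. In our topology, a generic trap grows more slowly than any prescribed rate along some sequence of points, and we obtain nothing for polynomial traps or flat tori. Third, above $E_1(N)$ we do not determine which standing waves are visited. Excited standing waves are exact solutions, so they cannot be excluded for all data. The statistical picture predicts that typical data still select the ground state, and this remains open.

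\appendix

\section{Details on the coefficients in (\ref{rec})}\label{app}

We prove that $\pi_n'(0)\neq0$ for all $n\ge1$. With $s=\theta_d$,
\[
\Delta_Ss^j=j(j-1)s^{j-2}-j(j+2\gamma)s^j .
\]
We look for $\pi_n=\sum_j\pi_{n,j}s^j$, with $j$ odd and $j\le2n+1$. If $f_{n,j}$ are the coefficients of the right side of \eqref{rec}, the equation becomes
\begin{equation}\label{tri}
\sigma_{n,j}\,\pi_{n,j}+(j+2)(j+1)\pi_{n,j+2}=f_{n,j},\qquad\sigma_{n,j}=(\mu_n+\gamma)^2-(j+\gamma)^2-\lambda,
\end{equation}
where $\pi_{n,2n+3}=0$.

Regard $\beta$ as a variable, with $\mu_n=(2n+1)\beta+2n$ and $\lambda=(\beta+\gamma)^2-(1+\gamma)^2$. For $0<\beta<1$ and $j\le2n-1$ we have $\mu_n>j$ and $\lambda<0$, so $\sigma_{n,j}>0$. The remaining diagonal coefficient is
\[
\sigma_{n,2n+1}=4n\big[(n+1)\beta^2+(2n+1+\gamma)\beta-1\big].
\]
Thus every $\sigma_{n,j}$ is a nonzero polynomial with rational coefficients. The system \eqref{tri} determines the $\pi_{n,j}$ as elements of $\mathbb Q(\beta)$, which can be evaluated at our transcendental $\beta$. It suffices to show that the rational function $\pi_{n,1}=\pi_n'(0)$ is not zero. We show that it has a pole.

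The polynomial $\sigma_{n,2n+1}$ has a root $\beta^{(n)}\in(0,1)$. The bracket above increases with $n$, so at $\beta=\beta^{(n)}$ we have $\sigma_{k,2k+1}<0$ for $1\le k<n$. By induction on $k<n$, all coefficients of $\pi_k$ are regular at $\beta^{(n)}$, and the leading coefficient
\[
\pi_{k,2k+1}=\frac1{\sigma_{k,2k+1}}\sum_{k_1+k_2+k_3=k-1}\pi_{k_1,2k_1+1}\,\pi_{k_2,2k_2+1}\,\pi_{k_3,2k_3+1}
\]
has sign $(-1)^k$ there. Hence all the $f_{n,j}$ are regular at $\beta^{(n)}$, and $f_{n,2n+1}$ is a sum of nonzero terms of the same sign. So $\pi_{n,2n+1}$ has a pole at $\beta^{(n)}$. Since $\sigma_{n,j}>0$ for $j\le2n-1$, equation \eqref{tri} passes this pole successively to $\pi_{n,2n-1},\dots,\pi_{n,1}$. \qed

\end{document}
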